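\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}^{n}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Characteristic varieties and polynomial identities]{Fibred subtori of characteristic varieties and the rank of polynomial identities}
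\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{hypersurface complement, hyperplane arrangement, characteristic variety, Sylvester--Gallai theorem, polynomial identity testing.}
\subjclass[2020]{14J70, 32S22, 52C35, 68Q06}

\begin{document}

\begin{abstract}
Suppose that the complement of a complex hypersurface dominates a $k$-dimensional subvariety of a torus with finite stabilizer. Such a map gives a subtorus of the $k$-th characteristic variety. We show that the transcendence degree of the irreducible equations involved in the map is bounded in terms of $k$ and their largest degree alone. For hyperplane arrangements we obtain the bound $12k$, and for real arrangements the optimal bound $4k$. As applications, we prove in characteristic zero the linear rank conjecture of Dvir and Shpilka for depth three identities, and the boundedness of the rank of depth four identities conjectured by Beecken--Mittmann--Saxena and Gupta. The latter gives a deterministic polynomial time identity test for depth four circuits with bounded top and bottom fan-in.
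\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Foreword}
The characteristic varieties of a hypersurface complement record the rank one local systems with non-zero homology. Liu and Maxim \cite{LM} proved that, below the top degree, they are bounded above by the local characteristic varieties at the strata of any one irreducible component. Their bound imposes only one equation on the monodromy around the components which miss the stratum. It therefore does not say whether a given part of a characteristic variety actually comes from a single stratum, of codimension bounded in terms of the homological degree.

For hyperplane arrangements and degree one, much is known. By Arapura \cite{A}, the positive-dimensional components through the identity come from maps onto curves. Falk and Yuzvinsky \cite{FY} described these maps by multinets, and Pereira and Yuzvinsky \cite{PY} proved that the hyperplanes involved have rank at most five. Maps to varieties of higher dimension were studied by Cohen, Denham, Falk and Varchenko \cite{CDFV}.

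The same question arises in algebraic complexity. An identity $T_1+\dots+T_s=0$, in which each $T_a$ is a product of polynomials of degree at most $\delta$, maps a hypersurface complement to the complement of $s$ general hyperplanes in $\mathbb{CP}^{s-2}$. Bounding the rank of the factors is the basic problem in one approach to deterministic identity testing, see \cite{DS,BMS,Gu}.

\subsection{Main results}
Let $f_1,\dots,f_r$ be pairwise non-proportional irreducible polynomials on $\C^{n+1}$, and set
$$M=\C^{n+1}\setminus\{f_1\cdots f_r=0\}.$$
The $k$-th characteristic variety $\V_k(M)$ lies in the character torus $(\C^*)^r$ of $M$, whose coordinate $t_i$ is the monodromy around $\{f_i=0\}$. Up to a translation, a morphism from $M$ to a torus $\mathbb T=(\C^*)^\tau$ has the form
\begin{equation}\label{phi}
\varphi=\prod_{i=1}^r f_i^{u_i},\qquad u_i\in\Z^\tau,
\end{equation}
where $f^u=(f^{u^1},\dots,f^{u^\tau})$. Let $Y$ be the closure of $\varphi(M)$.

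\begin{definition}
Assume that $\dim Y=k$ and that the stabilizer $\{g\in\mathbb T\mid gY=Y\}$ is finite. We then call
$$B_\varphi=\{(\chi(u_1),\dots,\chi(u_r))\mid \chi\in\Hom(\Z^\tau,\C^*)\}$$
a {\it fibred subtorus of level $k$}. Its {\it support} is the set of those $f_i$ for which $t_i$ is not identically $1$ on $B_\varphi$, that is, for which $u_i\ne0$.
\end{definition}

A fibred subtorus of level $k$ is contained in $\V_k(M)$, see Proposition \ref{pchar}. By \cite{A}, every positive-dimensional component of $\V_1(M)$ through the identity is fibred of level one. Our main result is the following (see Section \ref{S4}).

\begin{thm}\label{A}
Assume that $\deg f_i\le\delta$ for all $i$. Then the support of a fibred subtorus of level $k$ has transcendence degree at most
$$R(k,\delta)=(2\delta)^{7(k+1)^3},$$
and it spans a vector space of dimension at most $\binom{R(k,\delta)+\delta}{\delta}$.
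\end{thm}

The bound does not depend on $n$, on $r$, or on the exponents $u_i$, and nothing is assumed about the singularities. For hyperplane arrangements a different argument gives the correct order of growth (see Section \ref{S5}).

\begin{thm}\label{B}
If the $f_i$ are linear forms, the support of a fibred subtorus of level $k$ has rank at most $12k$. If they are real linear forms, it has rank at most $4k$, and this bound is attained for every $k$.
\end{thm}

In the language of \cite{LM}, we obtain the following locality statement.

\begin{cor}\label{local}
Let the $f_i$ be homogeneous of degree at most $\delta$, and let $B$ be a fibred subtorus of level $k\geq1$.
\begin{enumerate}
\item[(a)] If $n\ge R(k,\delta)$, the hypersurfaces in the support of $B$ contain a common subvariety of $\CP$ of codimension at most $R(k,\delta)$.
\item[(b)] If $\delta=1$ and $n\ge12k$, there is a point $x$ on a stratum of codimension at most $12k$, with local complement $M^*_x$, such that
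$$B\subset\V_k(M_x^*)\times\{t_i=1\text{ for all $i$ with }f_i(x)\ne0\}.$$
\end{enumerate}
\end{cor}

An identity of non-zero polynomials $T_1+\dots+T_s=0$ is {\it simple} if the $T_a$ have no common factor, and {\it minimal} if no proper non-empty subsum vanishes.

\begin{thm}\label{C}
Let $T_1+\dots+T_s=0$ be a simple minimal identity over a field of characteristic zero.
\begin{enumerate}
\item[(a)] If each $T_a$ is a product of polynomials of degree at most $\delta$, then these polynomials have transcendence degree at most $(2\delta)^{7(s-1)^3}$. The dimension of their span is also bounded in terms of $s$ and $\delta$.
\item[(b)] If each $T_a$ is a product of linear forms, then these forms have rank at most $12(s-2)$. Over $\mathbb R$, the largest possible rank is exactly $4(s-2)$.
\end{enumerate}
\end{thm}

A bound depending only on $s$ and $\delta$ in (a) was conjectured by Beecken, Mittmann and Saxena \cite{BMS} and by Gupta \cite{Gu}. For $\delta\geq2$, the earlier cases known to us have three terms: $\delta=2$ is due to Peleg and Shpilka \cite{PS}, and arbitrary $\delta$ to Garg, Oliveira and Sengupta \cite{GOS}. A linear bound in (b) was conjectured by Dvir and Shpilka \cite{DS}. Over $\mathbb R$, Kayal and Saraf \cite{KS} proved the bound $s^{O(s)}$, and Saxena and Seshadhri \cite{SS} improved it to $O(s^2)$. The latter holds over $\C$ by \cite{SS} together with \cite{DSW}.

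\begin{cor}\label{pit}
For fixed $s$ and $\delta$, there is a deterministic polynomial time black-box algorithm which decides whether a sum of $s$ products of polynomials of degree at most $\delta$ over $\Q$ is zero.
\end{cor}

A quasi-polynomial algorithm was given by Dutta, Dwivedi and Saxena \cite{DDS}.

\begin{remark}
We do not treat translated components, and Example \ref{spike} shows that no rank bound holds for arbitrary subtori of $\V_2(M)$. The bound in Theorem \ref{C}(a) is polynomial in $\delta$. We do not obtain the polynomial dependence on $s$ which is also proposed in \cite{BMS}.
\end{remark}

\subsection{Summary and applications}
Section \ref{S2} collects facts on subvarieties of tori and on Hermitian metrics.

In Section \ref{S3}, we restrict the $f_i$ to a generic affine space of bounded dimension. The K\"ahler differentials of the coefficients of each restricted polynomial span a vector space of bounded dimension. We show that, if these vector spaces are well spread, then a few hypersurfaces chosen at random have a normal crossing point which lies on no other hypersurface.

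In Section \ref{S4}, we show that such points would force $Y$ to have an infinite stabilizer. So the vector spaces are never well spread, and a definite proportion of their total dimension disappears when a few polynomials are treated as constants. A degree estimate shows that this can be repeated only a bounded number of times. This proves Theorem \ref{A}.

Section \ref{S5} deals with hyperplane arrangements. It contains a linear bound for the complex version of a theorem of Bonnice and Edelstein (Proposition \ref{flats}). The applications to identities are in Section \ref{S6}.

Several ingredients come from earlier work. Lemma \ref{metric} is a form of Barthe's isotropic position \cite{Ba}, whose subspace version was applied to Sylvester--Gallai problems by Dvir and Hu \cite{DH}. Our counting of dependent triples follows the spirit of \cite{DSW}. Related estimates were applied to the rigidity of configurations and to incidences of curves in \cite{DGOS}. The residue argument in Lemma \ref{add} is of the kind used by Ax \cite{Ax}.

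\medskip
\noindent{\it Convention:} All subfields of $\C$ considered below are countable. We fix an algebraically closed subfield $K_0$ containing the coefficients of the $f_i$. Tangent spaces of $\mathbb T$ are identified with $\C^\tau$ by translation.

\section{Characteristic varieties and maps to tori}\label{S2}
In this section, we fix notation and prove the lemmas which are common to Theorems \ref{A} and \ref{B}.

\subsection{Algebraic preliminaries}
Let $K\subset\C$ be algebraically closed. We write $\Omega_K$ for the complex vector space of K\"ahler differentials of $\C$ over $K$. Its dual is the space $\Der_K$ of derivations of $\C$ which vanish on $K$. For a finite tuple $a$ of complex numbers, the span $\langle da\rangle\subset\Omega_K$ has dimension $\td(a/K)$. Hence
\begin{equation}\label{tdint}
\dim(\langle da\rangle\cap\langle db\rangle)=\td(a/K)-\td(a/K(b)).
\end{equation}
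The {\it locus of $a$ over $K$} is the smallest variety defined over $K$ which contains $a$, and $a$ is called a {\it generic point} of it over $K$. The locus is irreducible and smooth at $a$, with tangent space $\{\partial a\mid\partial\in\Der_K\}$. Any two of its generic points are conjugate under an automorphism of $\C$ fixing $K$. In these notations a polynomial stands for the tuple of its coefficients.

\subsection{Subvarieties with finite stabilizer}
Let $Y\subset\mathbb T$ be irreducible, defined over $K_0$, with finite stabilizer. Let $y$ be a generic point of $Y$ over $K_0$.

\begin{lem}\label{tangent}
Let $K\supset K_0$ be algebraically closed, and let $Y'$ be the locus of $y$ over $K$. Then $T_yY'\cap K^\tau=0$. In particular, $T_yY\cap\Q^\tau=0$.
\end{lem}
\begin{proof}
Suppose that $0\neq w\in T_yY'\cap K^\tau$. The invariant vector field $w$ is defined over $K$ and is tangent to $Y'$ at a generic point, so its flow preserves $Y'$. Thus the stabilizer of $Y'$ is an algebraic subgroup of $\mathbb T$ of positive dimension. Its Lie algebra contains a non-zero $w'\in\Z^\tau$, and $w'\in T_yY'\subset T_yY$. By the same reasoning over $K_0$, the flow of $w'$ preserves $Y$, a contradiction.
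\end{proof}

\begin{lem}\label{add}
Let $Z_1,\dots,Z_q\subset\mathbb T$ be irreducible subvarieties with $y\in Z_1\cdots Z_q\subset Y$. Then $\sum_a\dim Z_a\le\dim Y$.
\end{lem}
\begin{proof}
It suffices to show that the fibre over $y$ of the multiplication map $\prod_a Z_a\to Y$ is finite. Let $(z_1,\dots,z_q)$ be a morphism from a smooth irreducible curve $\Gamma$ to this fibre. For $c\in\Gamma$, the curve $z_a(\cdot)\prod_{b\ne a}z_b(c)$ lies in $Y$ and passes through $y$ at $c$. So the logarithmic derivative of $z_a$ takes all its values in the fixed space $T_yY$. Its residues at the punctures of $\Gamma$ lie in $T_yY\cap\Z^\tau=0$. Hence the coordinates of $z_a$ have no zeros or poles on the completion of $\Gamma$, and $z_a$ is constant.
\end{proof}

\subsection{Characteristic varieties}
By definition, $\V_k(M)$ is the Zariski closed set of rank one local systems $\cL$ with $H_k(M,\cL)\ne0$. Replacing homology by cohomology changes it by inversion, which preserves every subtorus. The next result is a consequence of generic vanishing. It is not needed for the rank bounds.

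\begin{prop}\label{pchar}
A fibred subtorus $B_\varphi$ of level $k$ is contained in $\V_k(M)$.
\end{prop}
\begin{proof}
We use the following results of Gabber and Loeser \cite{GL}, see also \cite{LMW}. If $P$ is a perverse sheaf on $\mathbb T$ and $\cL$ is a general rank one local system, then $H^i(\mathbb T,P\otimes\cL)=0$ for $i\ne0$, so $\chi(P)\ge0$. If $P$ is simple and $\chi(P)=0$, then its support is invariant under a subtorus of positive dimension.

Let $P={}^p\mathcal H^k(R\varphi_*\C_M)$. Over a dense open subset of $Y$ it equals $R^0\varphi_*\C_M[k]$, so $IC_Y$ is one of its composition factors. For general $\cL$ we get
$$\dim H^k(M,\varphi^*\cL)=\chi(P)\ge\chi(IC_Y)>0.$$
The claim follows because $\V_k(M)$ is closed.
\end{proof}

\begin{example}\label{spike}
Let $M\subset\C^{n+1}$, $n\ge2$, be defined by $\prod_{i=1}^nx_i(x_i+x_0)\ne0$. Consider $\varphi=(1+x_0/x_i)_{i=1}^n$, which is dominant, and a general $\cL$ on $(\C^*)^n$. On
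$$M\setminus\{x_0=0\}\cong\C^*\times(\C\setminus\{0,1\})^n,$$
the cohomology of $\varphi^*\cL$ vanishes in degrees less than $n$. On $M\cap\{x_0=0\}$ the local system is trivial. The Gysin sequence gives $H^2(M,\varphi^*\cL)\ne0$. So $\V_2(M)$ contains a subtorus whose support has rank $n+1$.
\end{example}

\subsection{Hermitian metrics}
\begin{lem}\label{metric}
Let $W_i$ be finitely many subspaces of a finite-dimensional complex vector space $W$, and let $x_i\ge0$. Assume that $\sum_ix_i\dim(W_i\cap U)\le\theta\dim U$ for all subspaces $U\subset W$. Then, for every $\theta'>\theta$, there is a Hermitian metric on $W$ for which the orthogonal projections $P_i$ onto $W_i$ satisfy $\sum_ix_iP_i\le\theta'$.
\end{lem}
\begin{proof}
Fix a metric $h_0$, and take determinants relative to it. For metrics $h\le h_0$ set
$$\psi(h)=\sum_ix_i\log\det(h|_{W_i})-\theta'\log\det h.$$
Let $\lambda_1\le\dots\le\lambda_d\le\lambda_{d+1}:=1$ be the eigenvalues of $h$, where $d=\dim W$. Consider a sequence with $\lambda_1\to0$ along which orthonormal eigenbases converge, and let $U_c$ be the span of the first $c$ vectors of the limit basis. In this basis, the Pl\"ucker coordinate of $W_i$ indexed by the jumps of $c\mapsto\dim(W_i\cap U_c)$ is non-zero. The Cauchy--Binet formula then gives
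$$\log\det(h|_{W_i})\ge-\sum_c\dim(W_i\cap U_c)\log(\lambda_{c+1}/\lambda_c)-O(1).$$
Hence $\psi(h)\ge(\theta'-\theta)\log(1/\lambda_1)-O(1)\to\infty$. It follows that $\psi$ attains its minimum at some $h$.

Let $v$ be a unit vector for $h$. Replacing $h(w,w)$ by $h(w,w)-\epsilon|h(w,v)|^2$ changes $\psi$ by
$$\sum_ix_i\log(1-\epsilon|P_iv|^2)-\theta'\log(1-\epsilon)\ge0.$$
Letting $\epsilon\to0^+$ we get $\sum_ix_i|P_iv|^2\le\theta'$.
\end{proof}

We also use the following inequality for unit vectors $w_1,\dots,w_q$ in a Hermitian plane:
\begin{equation}\label{plane}
\sum_{a\ne b}|\langle w_a,w_b\rangle|^2\ge\frac{q^2}2-q.
\end{equation}
It is the inequality $\tr(A^2)\ge(\tr A)^2/2$ for the sum $A$ of the projections onto the $w_a$. For $q=3$ it says that the sum over the three unordered pairs is at least $3/4$.

\section{Generic sections and normal crossing points}\label{S3}
In this section, the map $\varphi$ plays no role. We assume that $\deg f_i\le\delta$, fix an integer $m\ge2$, and set $D=\binom{m+\delta}{m}$.

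\subsection{Closed sets}
Choose an affine map $\iota:\C^m\to\C^{n+1}$ whose coefficients are algebraically independent over $K_0$. Let $K_\infty$ be the algebraic closure of $K_0(\iota)$, and set
$$F_i=f_i\circ\iota\in\C[z],\qquad z=(z_1,\dots,z_m).$$
By Bertini's theorem the $F_i$ are irreducible. They are pairwise non-proportional, and $\deg F_i=\deg f_i$. We write $\nabla$ for gradients, while $d$ and derivations $\partial$ act on the coefficients of a polynomial.

Let $L_i\subset(\C^{n+1})^*$ be the span of the covectors $(\nabla f_i)(\iota(z))$, $z\in\C^m$. Then $1\le\dim L_i\le D$.

\begin{definition}
A set $S\subset\{1,\dots,r\}$ is {\it closed} if it contains every $i$ with $L_i\subset\sum_{h\in S}L_h$. For such a set we write $\nu(S)=r-|S|$, and we let $K_S$ be the algebraic closure of $K_0(F_h\mid h\in S)$.
\end{definition}

For the rest of this section fix a closed set $S$ with $\nu=\nu(S)>0$, and put $K=K_S$. For $i\notin S$, let $\cF_i$ be the locus of $F_i$ over $K$, and set
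$$W_i=\langle dF_i\rangle\subset\Omega_K,\qquad d_i=\dim W_i=\dim\cF_i\le D,\qquad W=\sum_{i\notin S}W_i.$$
The next lemma says that the hypersurfaces outside $S$ move freely over $K$.

\begin{lem}\label{free}
Let $i\notin S$.
\begin{enumerate}
\item[(a)] There is a non-zero $g\in\C[z]$ with $\deg g<\deg F_i$ such that, for every affine function $\lambda$ on $\C^m$, we have $\lambda g=\partial F_i$ for some $\partial\in\Der_K$. In particular, $d_i\ge1$.
\item[(b)] If $F_i(q)=0$ and $\td(q/K(F_i))=m-1$, then the $2m$ coordinates of $(q,\nabla F_i(q))$ are algebraically independent over $K$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) As $S$ is closed, some $v\in\C^{n+1}$ is annihilated by all $L_h$, $h\in S$, but not by $L_i$. Since $\iota$ is generic, there is $\partial\in\Der_{K_0}$ with $\partial\iota=\lambda v$. For each $j$ we have $\partial F_j=\lambda\cdot(\nabla f_j)(\iota(z))(v)$. So $\partial$ vanishes on $K$, and we can take $g=(\nabla f_i)(\iota(z))(v)$.

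(b) Since $F_i$ is irreducible, all such $q$ are conjugate over $K(F_i)$. We may therefore assume that $g(q)\ne0$. Also $\nabla F_i(q)\ne0$. So the variety $\{(F,z)\in\cF_i\times\C^m\mid F(z)=0\}$ is smooth of dimension $d_i+m-1$ at $(F_i,q)$, which is thus a generic point of its component over $K$. By (a), the value and the gradient at $q$ of a tangent vector to $\cF_i$ can be prescribed arbitrarily. Hence the map $(F,z)\mapsto(z,\nabla F(z))$ from this variety to $\C^{2m}$ is a submersion at $(F_i,q)$. The claim follows.
\end{proof}

\subsection{Independent sets}
For a set $I$ of indices outside $S$, write $F_I=(F_i)_{i\in I}$ and $W_I=\sum_{i\in I}W_i$. We call $I$ {\it independent} if $|I|\le m$ and this sum is direct. In this case $F_I$ is a generic point of $\prod_{i\in I}\cF_i$ over $K$.

Let $\cZ(I)$ be the set of irreducible components of $\{F_I=0\}\subset\C^m$ which lie in no hypersurface defined over $K$. No $F_h$ with $h\in S$ vanishes identically on such a component. By B\'ezout's inequality, the members of $\cZ(I)$ have total degree at most $\delta^{|I|}$.

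\begin{prop}\label{strata}
Let $I$ be independent. Then $\cZ(I)\ne\emptyset$. If $Z\in\cZ(I)$ and $p$ is a generic point of $Z$ over $K_\infty$, then $\dim Z=m-|I|$, the gradients $\nabla F_i(p)$, $i\in I$, are linearly independent, and
\begin{equation}\label{tdp}
\td(p/K(F_J))=m-|J|\qquad\text{for all }J\subset I.
\end{equation}
\end{prop}
\begin{proof}
We begin with existence. Let $p'\in\C^m$ be generic over $K$. For $i\in I$ choose $q_i$ as in Lemma \ref{free}(b). Since $q_i$ is generic in $\C^m$ over $K$, there is $F_i'$ such that $(F_i',p')$ is conjugate to $(F_i,q_i)$ over $K$. Then $\td(F_i'/K(p'))=d_i-1$. We may choose the $F_i'$ algebraically independent of one another over $K(p')$. By Lemma \ref{free}(b), the vectors $\nabla F_i'(p')$ are then jointly generic, hence linearly independent. So $\td(p'/K(F_I'))\le m-|I|$, and
$$\td(F_I'/K)\ge m+\sum_{i\in I}(d_i-1)-(m-|I|)=\sum_{i\in I}d_i.$$
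Thus $F_I'$ is generic in $\prod\cF_i$, and it is conjugate to $F_I$ over $K$. Consequently $F_I$ has a zero which is generic in $\C^m$ over $K$, and $\cZ(I)\ne\emptyset$.

Now let $Z$ and $p$ be as in the statement. The point $p$ is generic in $\C^m$ over $K$, so it is not a zero of any non-zero member of $\cF_i$ with coefficients in $K$. Hence $\td(F_i/K(p))\le d_i-1$. We obtain
$$\sum_{i\in I}d_i+\dim Z=\td(F_I,p/K)\le m+\sum_{i\in I}(d_i-1).$$
Since $\dim Z\ge m-|I|$, equality holds. So the $F_i$ are algebraically independent of one another over $K(p)$, with transcendence degrees $d_i-1$. This gives \eqref{tdp}. In particular, Lemma \ref{free}(b) applies to $p$ and each $i\in I$, and the gradients are linearly independent as before.
\end{proof}

It follows that, for $J\subset I$, each member of $\cZ(I)$ lies in a unique member of $\cZ(J)$.

\subsection{Ordinary sets}
\begin{definition}
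An independent set $I$ is {\it ordinary} if no $F_j$ with $j\notin I$ vanishes identically on a member of $\cZ(I)$. For $\eta>0$, the closed set $S$ is {\it $\eta$-spread} if
$$\sum_{i\notin S}\dim(W_i\cap U)\le\eta\nu\dim U\qquad\text{for all subspaces }U\subset W.$$
\end{definition}

Sets with at most one element are ordinary. The next estimate is the only step in the proof of Theorem \ref{A} which uses a metric.

\begin{prop}\label{pairs}
Let $S$ be $\eta$-spread and let $I$ be ordinary. Call a pair $(b,e)$ of distinct indices outside $S\cup I$ {\rm bad} if $I\cup\{b\}$ and $I\cup\{e\}$ are ordinary, while $I\cup\{b,e\}$ is independent but not ordinary. Then there are at most $24m\delta^mD\eta\nu^2$ bad pairs.
\end{prop}
\begin{proof}
The proof has three steps.

\smallskip
\noindent{\it Step 1: A metric on $W/W_I$.}
By Lemma \ref{metric}, we can choose a metric on $W$ with $\sum_iP_i\le2\eta\nu$. Let $P_I$ be the projection onto $W_I$. Identify $W/W_I$ with $W_I^\perp$, and let $\overline P_i$ be the projection onto the image $\overline W_i$ of $W_i$. Call $e$ {\it far} if $\tr(P_IP_e)\le1/2$. Since $\dim W_I\le mD$, at most $4mD\eta\nu$ indices are not far. They occur in at most $8mD\eta\nu^2$ pairs.

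If $e$ is far, then $|w-P_Iw|^2\ge|w|^2/2$ for $w\in W_e$. Hence $|\overline P_ex|^2\le2|P_ex|^2$ for $x\in W_I^\perp$. So $\sum_{e\text{ far}}\overline P_e\le4\eta\nu$, and
\begin{equation}\label{trace}
\sum_{e\text{ far}}\ \sum_{j\notin S}\tr(\overline P_e\overline P_j)\le4D\eta\nu^2.
\end{equation}

\noindent{\it Step 2: The plane attached to a bad pair.}
Let $(b,e)$ be a bad pair of far indices. Choose $Z\in\cZ(I\cup\{b,e\})$ on which a further $F_j$ vanishes. Then
$$A_Z=\{j\notin I\mid F_j|_Z=0\}$$
is disjoint from $S$ and has at least three elements. Fix a generic point $p$ of $Z$ over $K_\infty$, and put $\Pi=\langle dp\rangle\cap W$. By \eqref{tdint} and Proposition \ref{strata},
$$\dim\Pi=|I|+2,\qquad\dim(\Pi\cap W_I)=|I|.$$
So the image $\overline\Pi$ of $\Pi$ in $W/W_I$ is a plane.

Let $j\in A_Z$. As $I$ is ordinary, $F_j$ does not vanish identically on the member of $\cZ(I)$ containing $Z$. Hence $\td(p/K(F_I,F_j))<m-|I|$. By \eqref{tdint}, the space $\Pi\cap(W_I+W_j)$ has dimension greater than $|I|$. We can therefore choose a unit vector $w_j\in\overline\Pi\cap\overline W_j$.

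\smallskip
\noindent{\it Step 3: Counting.}
Let $B_Z\subset A_Z$ consist of the indices in those bad pairs of far indices for which $Z$ was chosen. Apply \eqref{plane} to the vectors indexed by $B_Z$ if $|B_Z|\ge3$, and by $B_Z$ and one more element of $A_Z$ if $|B_Z|=2$. In both cases
$$|B_Z|(|B_Z|-1)\le4\sum_{e\in B_Z}\ \sum_{j\in A_Z\setminus\{e\}}|\langle w_e,w_j\rangle|^2
\le4\sum_{e\in B_Z}\ \sum_{j\in A_Z\setminus\{e\}}\tr(\overline P_e\overline P_j).$$
If $(e,j)$ occurs on the right, then $I\cup\{e\}$ is ordinary. So $Z$ is a component of the proper intersection of $\{F_j=0\}$ with a member of $\cZ(I\cup\{e\})$. By B\'ezout's inequality, a given $(e,j)$ occurs for at most $\delta^m$ varieties $Z$. Summing over $Z$ and using \eqref{trace}, we find at most $16\delta^mD\eta\nu^2$ bad pairs of far indices. Together with Step 1, this proves the claim.
\end{proof}

\begin{prop}\label{random}
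Let $S$ be $\eta$-spread, let $0\ne H\in\C[z]$, and let $0<\epsilon\le1$ satisfy
$$100m(2\delta)^mD\eta\le\epsilon^2,\qquad 2m\delta^m\deg H\le\epsilon\nu.$$
Choose at most $m$ indices $e_1,e_2,\dots$ successively, each uniformly from a set of at least $\epsilon\nu$ indices outside $S$ which may depend on the earlier choices. Then, with positive probability, they are distinct, they form an ordinary set $I$, and $H$ vanishes identically on no member of $\cZ(I)$.
\end{prop}
\begin{proof}
Write $I_a=\{e_1,\dots,e_a\}$. There are three ways to fail.

First, $W_{e_a}\cap W_{I_{a-1}}\ne0$ for some $a$. This includes the case of a repeated index. As $S$ is $\eta$-spread, at most $mD\eta\nu$ values of $e_a$ have this property. So the probability is at most $m^2D\eta/\epsilon$.

Second, the first case does not occur, but some subset of $I$ is not ordinary. A minimal such subset has the form $J\cup\{b,e\}$, where $b,e$ are its last two elements and form a bad pair for $J$. Fix the positions of this subset in the sequence. Given the choices made before $b$, each value of $(b,e)$ has probability at most $(\epsilon\nu)^{-2}$. By Proposition \ref{pairs}, the total probability is at most $2^m\cdot24m\delta^mD\eta/\epsilon^2$. The first two cases together have probability at most $1/4$.

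Third, all subsets of $I$ are ordinary, and there is a first $a$ such that $H$ vanishes on some $Z\in\cZ(I_a)$. Then $Z$ is a component of the proper intersection of $\{H=0\}$ with a member of $\cZ(I_{a-1})$. Given $I_{a-1}$, this leaves at most $\delta^m\deg H$ possibilities for $Z$. Moreover $Z$ determines $e_a$, because $I_a$ is ordinary. So the probability is at most $m\delta^m\deg H/(\epsilon\nu)\le1/2$.
\end{proof}

\section{Rank bounds for hypersurface complements}\label{S4}
In this section, we prove Theorem \ref{A}. Until its last proof we assume that $\tau\ge2$, that all $u_i$ in \eqref{phi} are non-zero, and that $Y$ has finite stabilizer. We use the notation of Section \ref{S3}, with
$$m=\tau^2,\qquad\beta=\frac1{4m\tau\delta^{m+1}},\qquad\eta=\frac{\beta^{2\tau}}{100m(2\delta)^mD}.$$

\subsection{Logarithmic derivatives}
Put $\Phi=\varphi\circ\iota$. For a closed set $S$, let $\cR_S\subset\C(z)^\tau$ be the span over $\C(z)$ of the vectors
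$$\partial\log\Phi=\sum_{i\notin S}\frac{\partial F_i}{F_i}\,u_i,\qquad\partial\in\Der_{K_S}.$$
If $S\subset S'$ then $\cR_{S'}\subset\cR_S$. By Lemma \ref{free}(a), for each $i\notin S$ one of these vectors has a pole along $\{F_i=0\}$. In particular, $\cR_S\ne0$ if $\nu(S)>0$.

\begin{lem}\label{noconst}
We have $\cR_S\cap K_S(z)^\tau=0$.
\end{lem}
\begin{proof}
Suppose that $w=\sum_ac_a\,\partial_a\log\Phi$ is a non-zero vector in the intersection. Choose $z_0\in\Q^m$ at which all the terms are regular, no $F_i$ vanishes, and $w(z_0)\ne0$. The point $y=\Phi(z_0)$ is generic in $Y$ over $K_0$. The vector $w(z_0)=\sum_ac_a(z_0)\,\partial_a\log y$ lies in $K_S^\tau$ and is tangent to the locus of $y$ over $K_S$. This contradicts Lemma \ref{tangent}.
\end{proof}

The next lemma shows that $\nu(S)$ cannot drop by a large factor unless $\dim\cR_S$ drops.

\begin{lem}\label{gap}
If $S\subset S'$ are closed and $\cR_S=\cR_{S'}$, then $\nu(S)\le(1+\tau^2\delta)\,\nu(S')$.
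\end{lem}
\begin{proof}
Write $K'=K_{S'}$. Choose a basis of $\cR_{S'}$ among the vectors $(\prod_{i\notin S'}F_i)\,\partial\log\Phi$ with $\partial\in\Der_{K'}$, and let $\gamma$ be its exterior product. The coordinates of $\gamma$ are polynomials of degree at most $\tau\delta\nu(S')$. Write $\gamma=\sum_ac_a\gamma_a$, where the $c_a\in\C$ are linearly independent over $K'$ and the $\gamma_a$ have coordinates in $K'[z]$. The $\gamma_a$ satisfy the same degree bound.

The map $w\mapsto(w\wedge\gamma_a)_a$ is injective on $K'(z)^\tau$. Indeed, a vector in its kernel lies in $\cR_{S'}$, so it is zero by Lemma \ref{noconst}. Thus this map has a non-zero $\tau\times\tau$ minor $\Delta$, and $\deg\Delta\le\tau^2\delta\nu(S')$.

Let $i\in S'\setminus S$. Choose $\partial\in\Der_{K_S}$ such that $F_i$ does not divide $\partial F_i$. Since $\cR_S=\cR_{S'}$, we have $\partial\log\Phi\wedge\gamma=0$. Taking the polar part along $\{F_i=0\}$ shows that $F_i$ divides $u_i\wedge\gamma$. As $F_i\in K'[z]$, it divides every $u_i\wedge\gamma_a$. Since $u_i\ne0$, it divides $\Delta$. Therefore $\nu(S)-\nu(S')\le\deg\Delta$.
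\end{proof}

\begin{prop}\label{notspread}
No closed set $S$ with $\nu=\nu(S)>0$ is $\eta$-spread.
\end{prop}
\begin{proof}
Suppose that $S$ is $\eta$-spread.

\smallskip
\noindent{\it Step 1: The span of the typical exponents.}
For a subspace $U\subset\C^\tau$ defined over $\Q$, let $N(U)$ be the number of $i\notin S$ with $u_i\notin U$. Choose $U$ minimal such that $N(U)<\beta^{\dim U}\nu$. The space $\C^\tau$ satisfies this inequality and the zero space does not, so $\ell=\dim U\ge1$. Put $\epsilon=\beta^{\ell-1}/2\ge\beta^\tau$. For every proper subspace $U'\subset U$ defined over $\Q$,
\begin{equation}\label{many}
\#\{i\notin S\mid u_i\in U\setminus U'\}=N(U')-N(U)\ge(\beta^{\ell-1}-\beta^\ell)\nu\ge\epsilon\nu.
\end{equation}
Consider the linear map $J(z):(\C^\tau)^*\to W$, depending rationally on $z$, given by
$$J(z)\alpha=\sum_{i\notin S}\alpha(u_i)\frac{(dF_i)(z)}{F_i(z)}.$$
Its generic rank is $\dim\cR_S$. The generic rank $\rho$ of its restriction to the annihilator $U^\perp$ is the dimension of the image of $\cR_S$ modulo $U$. By Lemma \ref{noconst}, $\cR_S$ does not contain $U$. Hence
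\begin{equation}\label{small}
\dim\cR_S<\rho+\ell.
\end{equation}
Only $N(U)$ of the $F_i$ occur in $J|_{U^\perp}$. After multiplying by their product, choose a non-zero $\rho\times\rho$ minor $H$ (with $H=1$ if $\rho=0$). Then $\deg H\le\tau\delta\beta^\ell\nu$. So $\epsilon$, $\eta$ and $H$ satisfy the hypotheses of Proposition \ref{random}.

\smallskip
\noindent{\it Step 2: A normal crossing point.}
We have $(\rho+1)\ell\le\tau^2=m$. Choose $\rho+1$ successive blocks of $\ell$ indices. Within a block, each index $e$ is chosen uniformly among those for which $u_e$ lies in $U$ but not in the span of the earlier exponents of that block. By \eqref{many}, Proposition \ref{random} applies. Together with Proposition \ref{strata}, it gives an ordinary set $I=I^0\sqcup\dots\sqcup I^\rho$ and a point $p$, generic in $\C^m$ over $K_S$, such that:
\begin{itemize}
\item for each $a$, the $u_e$ with $e\in I^a$ form a basis of $U$;
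\item $F_i(p)=0$ exactly for $i\in I$, and these $F_i$ have independent gradients at $p$;
\item $H(p)\ne0$.
\end{itemize}

\noindent{\it Step 3: The rank of $J$.}
For $e\in I$, differentiating $F_e(p)=0$ gives
$$\xi_e:=(dF_e)(p)=-\sum_{c=1}^m\frac{\partial F_e}{\partial z_c}(p)\,dp_c\ne0.$$
Since $\xi_e\in W_e$ and $I$ is independent, the $\xi_e$ are linearly independent. The map $J|_{U^\perp}$ is regular at $p$, with image of dimension $\rho$. This image cannot meet all the $\rho+1$ spaces $\langle\xi_e\mid e\in I^a\rangle$ non-trivially, as their sum is direct. So, for some $a$ and some $\alpha_1,\dots,\alpha_\rho\in U^\perp$, the vectors
$$J(z)\alpha_1,\ \dots,\ J(z)\alpha_\rho,\qquad(dF_e)(z)\quad(e\in I^a)$$
are linearly independent at $z=p$. They remain so at a nearby point $p'$ at which exactly the $F_e$ with $e\in I^a$ vanish.

Choose linear forms $\alpha'_e$, $e\in I^a$, whose restrictions to $U$ are dual to the basis $(u_e)_{e\in I^a}$. Then $F_e(z)J(z)\alpha'_e$ is regular at $p'$, with value $(dF_e)(p')$. Hence the generic rank of $J$ is at least $\rho+\ell$. This contradicts \eqref{small}.
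\end{proof}

\subsection{The rank bound}
\begin{thm}\label{main}
With the above assumptions, $\td\,\C(f_1,\dots,f_r)/\C\le(2\delta)^{7\tau^3}$.
\end{thm}
\begin{proof}
For a closed set $S$ put $\Psi(S)=\sum_{i\notin S}\dim W_i$, with the $W_i$ formed over $K_S$. Then $\Psi(S)\le D\nu(S)$. Starting from $S_0=\emptyset$, we construct closed sets $S_0\subsetneq S_1\subsetneq\cdots$ until all indices are included.

Suppose that $\nu(S_c)>0$. By Proposition \ref{notspread}, there is a subspace $U\subset W$ with
$$\sum_{i\notin S_c}\dim(W_i\cap U)>\eta\nu(S_c)\dim U.$$
We may assume that $U$ is spanned by the $W_i\cap U$. Then $U$ lies in the sum of $q_c$ of the spaces $W_i$, where $1\le q_c\le\dim U$. Let $S_{c+1}$ be the smallest closed set containing $S_c$ and these $q_c$ indices. The sum of the $L_h$ grows in dimension by at most $Dq_c$. The map $\Omega_{K_{S_c}}\to\Omega_{K_{S_{c+1}}}$ kills $U$, so
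\begin{equation}\label{drop}
\Psi(S_c)-\Psi(S_{c+1})\ge\eta\,\nu(S_c)\,q_c.
\end{equation}

As long as $\nu(S_c)>0$, the dimension of $\cR_{S_c}$ is non-increasing and lies between $1$ and $\tau$. Consider a maximal interval $a\le c\le b$ on which it is constant. By Lemma \ref{gap}, $\nu(S_c)\ge\nu(S_a)/(1+\tau^2\delta)$ on this interval. Summing \eqref{drop} gives $\sum_{c=a}^bq_c\le D(1+\tau^2\delta)/\eta$. There are at most $\tau$ such intervals, so
$$\dim\sum_{i=1}^rL_i\le\tau D^2(1+\tau^2\delta)/\eta.$$
By the Jacobian criterion at the generic point $\iota(0)$, the left side bounds the transcendence degree. Finally, $D\le(2\delta)^m$ and $\beta^{-1}\le(2\delta)^{m+1}$. So the right side is at most
$$200\tau^5\delta\,(2\delta)^{2\tau^3+4\tau^2+2\tau}\le(2\delta)^{7\tau^3}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Discard the $f_i$ outside the support. If $k=0$ nothing remains, so let $k\ge1$. Let $y$ be generic in $Y$ over $K_0$. By Lemma \ref{tangent}, each space $T_yY+\C u_i$ has dimension $k+1$. Choose a homomorphism $\pi:\mathbb T\to(\C^*)^{k+1}$ whose differential is injective on all these spaces. The image of $u_i$ is then not tangent to $\overline{\pi(Y)}$ at its generic point $\pi(y)$. So it remains non-zero after we divide by the identity component of the stabilizer of $\overline{\pi(Y)}$. The quotient torus embeds in $(\C^*)^{k+1}$, and the closure of the image of $Y$ in it has finite stabilizer. Theorem \ref{main}, with $\tau=k+1$, gives the first claim.

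Let $R$ be the transcendence degree of the $f_i$. A general affine subspace of dimension $R$ dominates the image of $(f_1,\dots,f_r)$. Hence restriction to it is injective on the span of the $f_i$, and this span has dimension at most $\binom{R+\delta}{\delta}$.
\end{proof}

\section{Hyperplane arrangements}\label{S5}
In this section, the $f_i$ are linear forms indexed by $E=\{1,\dots,r\}$, and $Y$ has dimension $k$ and finite stabilizer. A {\it flat} is a set $X\subset E$ which contains the index of every form in its span. It is {\it independent} if its forms are linearly independent.

\subsection{Degeneration along flats}
For a flat $X$, let $V_X$ be the common kernel of its forms. For flats $X\subset X'$ set
$$\varphi_{X'/X}=\prod_{i\in X'\setminus X}(f_i|_{V_X})^{u_i},\qquad u_{X'/X}=\sum_{i\in X'\setminus X}u_i,$$
and let $Y_{X'/X}$ be the closure of the image of $\varphi_{X'/X}$. We omit $X$ when it is empty. We denote by $X'/X$ the arrangement on $V_X$ obtained by collecting proportional forms. Up to a translation, $\varphi_{X'/X}$ is a map of type \eqref{phi} for this arrangement. By homogeneity, the one-parameter subgroup $u_{X'/X}$ stabilizes $Y_{X'/X}$. In particular, $u_E=0$.

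Let $X_0\subset\dots\subset X_q$ be flats, let $c_1>\dots>c_q$ be integers, and let $v_a\in V_{X_{a-1}}$ be general. For $i\in X_a\setminus X_{a-1}$, the leading term of $f_i(\sum_b\epsilon^{c_b}v_b)$ as $\epsilon\to0$ is $\epsilon^{c_a}f_i(v_a)$. Passing to the limit, we obtain
\begin{equation}\label{degen}
\sum_ac_au_{X_a/X_{a-1}}=0\quad\Longrightarrow\quad Y_{X_1/X_0}\cdots Y_{X_q/X_{q-1}}\subset Y_{X_q/X_0}.
\end{equation}

The proof of the next result looks for a stratum along one chosen hyperplane, as in the divisibility theorem of \cite{LM}, and then iterates. Here some $u_i$ may be zero.

\begin{prop}\label{core}
There is a flat $X$ of rank at most $2k$ such that $\dim Y_X=k$ and $\varphi_{E/X}$ is constant.
\end{prop}
\begin{proof}
We use induction on $\rk E$. If $k=0$ take $X=\emptyset$. If $k\geq1$ and $\rk E\le k+1$ take $X=E$. So assume that $k\ge1$ and $\rk E\ge k+2$. Dividing by $V_E$, we may also assume that $V_E=0$.

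Call a flat $X$ {\it splitting} if $Y_XY_{E/X}$ is a dense subset of $Y$. Both factors then have finite stabilizer, so $u_X=u_{E/X}=0$. By Lemma \ref{add}, their dimensions add up to $k$.

\smallskip
\noindent{\it Step 1: There is a splitting flat $X\ne E$ with $\dim Y_X\ge1$.}
Fix $e$ with $u_e\ne0$, and let $y$ be generic in $Y$ over $K_0$. The fibre $\varphi^{-1}(y)$ is a cone of dimension at least two, so its closure contains a non-zero point of $\{f_e=0\}$. Choose an analytic arc $x(\epsilon)$ which passes through this point at $\epsilon=0$ and lies in the fibre for $\epsilon\ne0$.

Let $c_1>\dots>c_q=0$ be the distinct orders of vanishing of the $f_i(x(\epsilon))$. Let $X_a$ be the flat of forms with order at least $c_a$, and $X_0=\emptyset$. The coefficient $v_a$ of $\epsilon^{c_a}$ in $x(\epsilon)$ lies in $V_{X_{a-1}}$. Comparing orders and leading coefficients in $\varphi(x(\epsilon))=y$, we find
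$$\sum_ac_au_{X_a/X_{a-1}}=0,\qquad y=\prod_a\varphi_{X_a/X_{a-1}}(v_a).$$
By \eqref{degen}, the product of the $Y_{X_a/X_{a-1}}$ lies in $Y$. It is defined over $K_0$ and contains $y$, so it is dense. Hence every $u_{X_a/X_{a-1}}$ stabilizes $Y$, and is zero. By \eqref{degen} again, $X=X_{q-1}$ is splitting. As $e\in X$, we have $k_1:=\dim Y_X\ge1$.

\smallskip
\noindent{\it Step 2: Induction.}
The induction hypothesis for $X$ gives a flat $X'\subset X$ of rank at most $2k_1$, with $\dim Y_{X'}=k_1$ and $\varphi_{X/X'}$ constant. Then $u_{X/X'}=u_{X'}=0$. By \eqref{degen} we have $Y_{X'}Y_{X/X'}=Y_X$ and
$$Y_XY_{E/X}\subset Y_{X'}Y_{E/X'}\subset Y.$$
So $X'$ is splitting, and it is not empty.

The induction hypothesis for $E/X'$ gives a flat $X''\supset X'$ with $\rk X''\le2k_1+2(k-k_1)$, such that $\varphi_{E/X''}$ is constant and $\dim Y_{X''/X'}=k-k_1$. As before, $Y_{X''/X'}$ is a translate of $Y_{E/X'}$. The inclusions $Y_{X'}Y_{X''/X'}\subset Y_{X''}$ and $Y_{X''}Y_{E/X''}\subset Y$ now show that $\dim Y_{X''}=k$.
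\end{proof}

\begin{prop}\label{boolean}
Assume that all $u_i\ne0$, and let $X$ be as in Proposition \ref{core}. Then every independent flat of $E/X$ has at most $k$ elements.
\end{prop}
\begin{proof}
Since $\varphi_{E/X}$ is constant, the $u_i$ sum to zero over each class of forms which are proportional on $V_X$. Let $G\supset X$ be a flat such that $G/X$ is independent with $q$ elements. The set $G\setminus X$ is a union of classes, so $\varphi_{G/X}$ and $\varphi_{E/G}$ are constant. By \eqref{degen}, $Y_G$ contains a translate of $Y_X$ and is contained in a translate of $Y$. So it is a translate of $Y$.

Choose a basis $x$ of the span of $X$, and a form $y_a$ in each of the $q$ classes. In these coordinates,
$$\varphi_G(x,y_1,\dots,y_q)=\varphi_X(x)\prod_{a=1}^q\varphi_a(x,y_a),$$
where $\varphi_a$ collects the factors from the $a$-th class. Take $(x,y_1,\dots,y_q)$ generic over $K_0$, and keep $x$ fixed. The forms of the $a$-th class have distinct zeros as functions of $y_a$, and non-zero exponents. So the image of $\varphi_a(x,\cdot)$ is a curve. Lemma \ref{add}, applied to $Y_G$, the point $\varphi_X(x)$ and these $q$ curves, gives $q\le k$.
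\end{proof}

\subsection{Independent flats}
Hansen \cite{Ha} proved that a real configuration of rank $\rho\ge3$ has a flat of rank $\rho-1$ which consists of a flat of rank $\rho-2$ and one further element. By induction, a real configuration of rank at least $2k+1$ has an independent flat with $k+1$ elements, see also \cite{BE}. Over $\C$, Geelen and Kroeker \cite{GK} proved such a statement with a bound exponential in $k$. We need a linear bound.

\begin{prop}\label{flats}
A finite set $A$ of non-zero, pairwise non-proportional complex vectors of rank $\rho$ has an independent flat with at least $\rho/10$ elements.
\end{prop}
\begin{proof}
{\it Step 1: Weights.}
Define flats $\emptyset=A_0\subsetneq A_1\subsetneq\dots\subsetneq A_l=A$ by choosing $A_c$ so as to minimize
$$\frac{\rk A_c-\rk A_{c-1}}{|A_c\setminus A_{c-1}|}.$$
An element $e\in A_c\setminus A_{c-1}$ has {\it level} $c$. We let $a_e$ be this minimal ratio, and $\bar e$ the image of $e$ in the $c$-th summand of $\bigoplus_c\langle A_c\rangle/\langle A_{c-1}\rangle$. A set $J\subset A$ is {\it graded independent} if the $\bar e$, $e\in J$, are linearly independent. Such a set is linearly independent.

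We have $\sum_ea_e=\rho$. By minimality, $a_e$ is a non-decreasing function of the level, and $\sum_{e\in J}a_e\le\dim\langle\bar e\mid e\in J\rangle$ for all $J\subset A$. By Edmonds' theorem \cite{Ed}, the non-negative vectors satisfying these inequalities are the convex combinations of indicator vectors of graded independent sets.

We shall construct graded independent flats $B$, one element at a time, together with weights $0\le x_e\le a_e$ such that:
\begin{itemize}
\item[(i)] $x$ is a convex combination of indicator vectors of sets $J\subset A\setminus B$ with $B\cup J$ graded independent;
\item[(ii)] $B\cup\{e\}$ is a flat whenever $x_e>0$.
\end{itemize}
We start with $B=\emptyset$ and $x=a$.

\smallskip
\noindent{\it Step 2: Bad pairs.}
Call a pair of distinct elements $b,e$ of the support of $x$ {\it bad} if $B\cup\{b,e\}$ is graded independent but is not a flat. We claim that the sum over ordered bad pairs satisfies
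\begin{equation}\label{badsum}
\sum_{(b,e)\text{ bad}}x_bx_e\le4\rho.
\end{equation}
Let $\theta>1$. By (i) and Lemma \ref{metric}, there is a metric on $\langle A\rangle/\langle B\rangle$ with $\sum_ex_eP_e\le\theta$, where $P_e$ is the projection onto the image of $e$. For $e,j\notin B$ put $g_{ej}=\tr(P_eP_j)$. Then $\sum_{e,j\notin B}x_ea_jg_{ej}\le\theta\rho$.

Let $b,e$ be a bad pair, and let $\Lambda$ be the set of elements of $A\setminus B$ in $\langle B,b,e\rangle$. Then $|\Lambda|\ge3$. For $j\in\Lambda\setminus\{b,e\}$, the expression of $j$ in terms of $B\cup\{b,e\}$ involves both $b$ and $e$, by (ii). If $j$ had lower level than $b$ or $e$, the terms of highest level in this expression would contradict graded independence. Hence $a_j\ge\max(x_b,x_e)$. Apply \eqref{plane} to $b,e,j$ and average over $j$:
$$\frac34x_bx_e\le x_bx_eg_{be}+\frac1{|\Lambda|-2}\sum_{j\in\Lambda\setminus\{b,e\}}(x_ba_jg_{bj}+x_ea_jg_{ej}).$$
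Now sum over unordered bad pairs. The first terms on the right contribute at most $\theta\rho/2$. An ordered pair $(b,j)$ with $x_b>0$ spans a plane modulo $\langle B\rangle$, by (ii). So it determines $\Lambda$, and it occurs for at most $|\Lambda|-2$ elements $e$. The remaining terms therefore contribute at most $\theta\rho$. Thus the sum of $x_bx_e$ over unordered bad pairs is at most $2\theta\rho$. Letting $\theta\to1$ gives \eqref{badsum}.

\smallskip
\noindent{\it Step 3: Enlarging $B$.}
Suppose that $\sigma=\sum_ex_e>0$. By \eqref{badsum}, there is $b$ with $x_b>0$ whose bad partners have total weight at most $4\rho/\sigma$. From each set $J$ in (i), remove at most one element so that $b\notin J$ and $B\cup\{b\}\cup J$ is graded independent. Then remove the bad partners of $b$. The resulting weights satisfy (i) and (ii) for $B\cup\{b\}$, and their sum $\sigma'$ satisfies $\sigma-\sigma'\le1+4\rho/\sigma$. Hence
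$$\sigma^2-\sigma'^2\le2\sigma+8\rho\le10\rho.$$
Initially $\sigma^2=\rho^2$. So at least $\rho/10$ steps are made before $\sigma$ becomes zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Discard the forms outside the support, and let $X$ be as in Proposition \ref{core}. By Propositions \ref{boolean} and \ref{flats}, the arrangement $E/X$ has rank at most $10k$. In the real case it has rank at most $2k$, by Hansen's theorem. Adding $\rk X\le2k$ gives both upper bounds.

The three terms of the identity
\begin{equation}\label{D4}
(x_1^2-x_2^2)(x_3^2-x_4^2)+(x_1^2-x_3^2)(x_4^2-x_2^2)+(x_1^2-x_4^2)(x_2^2-x_3^2)=0
\end{equation}
are pairwise coprime. Their ratios map the complement of a real arrangement of rank $4$ dominantly to $\mathbb{CP}^1$ minus three points. The product of $k$ copies of this map has level $k$ and rank $4k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
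The common zero set in $\C^{n+1}$ of the support is a non-empty fibre of a morphism whose image has dimension at most $R(k,\delta)$. This gives (a). For (b), let $x$ be a general point of the intersection in $\CP$ of the hyperplanes in the support. The map $\varphi$ is defined on the complement of the central arrangement of hyperplanes through $x$. That complement is homotopy equivalent to $M_x^*$, so Proposition \ref{pchar} gives the inclusion.
\end{proof}

\section{Polynomial identities}\label{S6}
In this section, we deduce the rank bounds for identities.

\begin{proof}[Proof of Theorem \ref{C}]
The coefficients generate a field which embeds in $\C$, so we work over $\C$. Let $f_1,\dots,f_r$ be the distinct irreducible factors of $T_1\cdots T_s$, and consider
$$\varphi=(T_1/T_s,\dots,T_{s-1}/T_s):M\to(\C^*)^{s-1}.$$
As the identity is simple, every $u_i$ is non-zero. The variety $Y$ lies in the hyperplane $y_1+\dots+y_{s-1}+1=0$, so $\dim Y\le s-2$.

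Suppose that a one-parameter subgroup with weights $(w_1,\dots,w_{s-1})\ne0$ stabilizes $Y$, and put $w_s=0$. Then $\sum_a\lambda^{w_a}T_a=0$ for all $\lambda\in\C^*$. So the sum of the $T_a$ with $w_a=0$ vanishes, against minimality. Hence $Y$ has finite stabilizer. Theorems \ref{A} and \ref{B} now give the upper bounds. If the given factors of the $T_a$ are reducible, they still lie in $\C[f_1,\dots,f_r]$, and the last paragraph of the proof of Theorem \ref{A} bounds their span.

It remains to attain the rank $4(s-2)$ over $\mathbb R$. For $s=3$ use \eqref{D4}. Given a simple minimal identity $T_1+\dots+T_s=0$, let $Q_1+Q_2+Q_3=0$ be a copy of \eqref{D4} in four new variables. Then
$$Q_3T_1+\dots+Q_3T_{s-1}-Q_1T_s-Q_2T_s=0$$
is a simple identity with $s+1$ terms, whose rank is larger by four. To see that it is minimal, substitute $Q_3=-Q_1-Q_2$ in a vanishing subsum. The coefficients of $Q_1$ and $Q_2$ are, up to sign, vanishing subsums of the original identity. So the subsum contains all the terms or none.
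\end{proof}

\begin{proof}[Proof of Corollary \ref{pit}]
Beecken, Mittmann and Saxena \cite{BMS} proved the following reduction in characteristic zero. Suppose that, in every simple minimal identity with at most $s$ terms and factors of degree at most $\delta$, the factors have transcendence degree less than $R$. Then sums of $s$ products of polynomials of degree at most $\delta$ have a deterministic black-box identity test. Its running time is polynomial in the number of variables and the number of factors, with exponent depending only on $s$, $\delta$ and $R$. By Theorem \ref{C}(a), $R$ can be chosen to depend only on $s$ and $\delta$.
\end{proof}

\end{document}
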